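\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathds{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cl}{\mathrm{cl}}

\title{The Lieb--Thirring inequality in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the best constant in the Lieb--Thirring inequality for the sum of the negative eigenvalues is at most $1+14/d$ times the semiclassical constant. The Lieb--Thirring conjecture is therefore asymptotically correct as the dimension $d$ tends to infinity. We also show that the factor $2/\sqrt3$, the best known so far, is not optimal in any dimension $d\ge3$.
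\end{abstract}

\maketitle

\section{Introduction}

The inequality of Lieb and Thirring \cite{LT75,LT76} controls the negative spectrum of a Schr\"odinger operator in $L^2(\R^d)$ by an integral of its potential,
\begin{equation}\label{eq:LT}
\Tr[-\Delta-V]_-\le L_{1,d}\int_{\R^d}V(x)_+^{1+\frac d2}\dd x .
\end{equation}
Here $t_\pm=\max\{\pm t,0\}$, and $L_{1,d}$ denotes the best constant. Weyl asymptotics show that $L_{1,d}\ge L^\cl_{1,d}$, where
\[
L^\cl_{\alpha,d}=\frac{\Gamma(\alpha+1)}{(4\pi)^{d/2}\,\Gamma(\alpha+1+d/2)} .
\]
It was conjectured in \cite{LT76} that
\begin{equation}\label{eq:conj}
L_{1,d}=L^\cl_{1,d}\qquad\text{for all } d\ge3,
\end{equation}
and that for $d=1,2$ the best constant comes from a potential with a single bound state.

The upper bound on $L_{1,d}/L^\cl_{1,d}$ has been lowered in several stages: to $\pi/\sqrt3$ by Eden and Foias \cite{EF} and Dolbeault, Laptev and Loss \cite{DLL}, to $1.456$ by Frank, Hundertmark, Jex and Nam \cite{FHJN}, and to $1.44655$ by Carvalho Corso and Ried \cite{CR}. In September 2026, Read and Schulz \cite{RS} settled the one-dimensional conjecture, also for operator-valued potentials, and deduced that
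\begin{equation}\label{eq:record}
L_{1,d}/L^\cl_{1,d}\le 2/\sqrt3=1.1547\ldots\qquad\text{for all } d\ge1 .
\end{equation}
For other eigenvalue moments in one dimension see \cite{OAI}. Each of these bounds is a one-dimensional estimate, carried to $\R^d$ by the lifting argument of Laptev and Weidl \cite{LW}, and so is independent of $d$. Since \eqref{eq:record} is an equality for $d=1$, no further progress can be made in this way.

We prove the following.

\begin{theorem}\label{thm:main}
The best constant in \eqref{eq:LT} satisfies
\begin{alignat}{2}
L_{1,d}/L^\cl_{1,d}&\le 1+\frac{14}{d}&\qquad&\text{for all } d\ge1,\label{eq:main}\\
L_{1,d}/L^\cl_{1,d}&<\frac{2}{\sqrt3}&&\text{for all } d\ge3.\label{eq:strict}
\end{alignat}
In particular, $L_{1,d}/L^\cl_{1,d}\to1$ as $d\to\infty$.
\end{theorem}

By the monotonicity of Aizenman and Lieb \cite{AL}, the same bounds hold for all eigenvalue moments of order $\alpha\ge1$. The explicit bound \eqref{eq:main} is better than \eqref{eq:record} for $d\ge91$. For $3\le d\le 90$ the improvement given by our proof is small, and we have not computed it.

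We work with the kinetic form of \eqref{eq:LT}. For a trace class operator $0\le\gamma\le1$ on $L^2(\R^d)$ with density $\rho(x)=\gamma(x,x)$, put
\[
T=\Tr(-\Delta\gamma),\qquad E=K_d^\cl\int_{\R^d}\rho^{1+\frac2d}\dd x,\qquad F=\int_{\R^d}|\nabla\sqrt\rho\,|^2\dd x ,
\]
where $K^\cl_d=\frac{d}{d+2}(2\pi)^2|B_1|^{-2/d}$ and $|B_1|$ is the volume of the unit ball. If $k_d$ is the largest number such that $T\ge k_dE$ for all $\gamma$, then by the usual duality
\begin{equation}\label{eq:dual}
L_{1,d}/L^\cl_{1,d}=k_d^{-d/2}.
\end{equation}
Thus \eqref{eq:record} says that $k_d\ge\theta_d:=(3/4)^{1/d}$, and \eqref{eq:main} will follow from $k_d\ge1-O(d^{-2})$.

Our proof has four ingredients.

\begin{itemize}
\item We show that the lifting argument has a \emph{positive remainder}: from the fourth direction on, each direction yields a piece of the gradient term $F$. This rests on a sharpening of Stubbe's monotonicity in Planck's constant \cite{Stubbe}.

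\item In the \emph{first direction} we obtain the semiclassical constant, up to an error which measures how far the state is from being translation invariant. Here we use the cumulative mass matrix of \cite{RS} with a different auxiliary function. Since the first direction is arbitrary, the error comes with a factor $1/d$.

\item For a \emph{minimizing state}, two sum rules bound this error in terms of $\sqrt F$. The remainder then absorbs all but $O(d^{-2})$ of it. This step needs an upper bound on the density.

\item We remove that restriction by a \emph{localization in the density}, as in the work of Seiringer and Solovej \cite{SS}.
\end{itemize}

Sections \ref{sec:lift}--\ref{sec:loc} treat these points in turn and prove \eqref{eq:main}. Section \ref{sec:low} proves \eqref{eq:strict}, where $d=3$ needs a separate argument.

The first ingredient alone strengthens \eqref{eq:record} as follows.

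\begin{theorem}\label{thm:remainder}
Let $d\ge4$. For every trace class operator $0\le\gamma\le1$ with $T<\infty$,
\[
T\ge \theta_d\,E+c_d\,F,\qquad\text{where}\quad c_d=\frac1d\sum_{j=4}^d\frac{j-3}{3(j-1)} .
\]
\end{theorem}

The constants $c_d$ increase to $1/3$, which is also the limit of the coefficient $(d-2)/(3d)$ in the formal gradient expansion of the kinetic energy. A gradient term of the opposite sign appears in the inequality of Nam \cite{Nam}, later sharpened in \cite{SS}: for every $\eps>0$ there is a constant $C_{d,\eps}>0$ such that
\begin{equation}\label{eq:Nam}
T\ge(1-\eps)E-C_{d,\eps}F .
\end{equation}

We do not prove \eqref{eq:conj} in any fixed dimension, and we do not improve \eqref{eq:record} for $d=2$. Our error in the first direction is of order $\sqrt F$, whereas the gain is of order $F$. For slowly varying densities the gain therefore cannot absorb the whole error.

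\section{Lifting with a remainder}\label{sec:lift}

Call $P$ \emph{admissible} if it is the orthogonal projection onto the span of finitely many real orthonormal Schwartz functions $u_1,\dots,u_N$. It suffices to prove our lower bounds on $T$ for $\gamma=P$ admissible. Indeed, replacing the kernel of $\gamma$ by its real part changes neither $T$ nor $\rho$, an operator $0\le\gamma\le1$ of finite rank is a convex combination of projections, and $E$ and $F$ are convex and lower semicontinuous in $\rho$.

We write $x=(x_1,x')$, $T_j=\Tr(-\partial_j^2P)$ and $F_j=\int|\partial_j\sqrt\rho\,|^2$, and consider the operators
\[
R(x_1)=\sum_{a=1}^N|u_a(x_1,\cdot)\rangle\langle u_a(x_1,\cdot)|\qquad\text{on } L^2(\R^{d-1}).
\]
We use two known results. Read and Schulz \cite[Proposition 4]{RS} proved that
\begin{equation}\label{eq:RS}
T_1\ge\frac{\pi^2}{4}\int_\R\tr R^3\dd x_1 .
\end{equation}
Laptev and Weidl \cite{LW} proved that, if $\alpha\ge3/2$ and $\mathcal V$ takes values in the nonnegative compact operators on a separable Hilbert space, then
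\begin{equation}\label{eq:LW}
\Tr[-\partial_t^2-\mathcal V]_-^\alpha\le L^\cl_{\alpha,1}\int_\R\tr\mathcal V(t)^{\alpha+\frac12}\dd t .
\end{equation}
We also note that, by Young's inequality for traces, a semibounded operator $h$ and a finite rank operator $R\ge0$ satisfy
\begin{equation}\label{eq:Young}
\tr(hR)+\frac{\pi^2}{3}\tr R^3\ge-\frac{2}{3\pi}\tr h_-^{3/2}.
\end{equation}

The aim of this section is the following bound.

\begin{proposition}\label{prop:lift}
For $d\ge4$ and admissible $P$,
\[
\frac{\pi^2}{3}\int_\R\tr R^3\dd x_1+\sum_{j=2}^dT_j\ge E+\sum_{j=4}^d\frac{j-3}{3(j-1)}\,F_j .
\]
\end{proposition}

We first recall two classical sum rules; compare \cite{HS}. A potential on $\R^m$ is called \emph{confining} if $V=V_0-\eps|x|^2-\mu$ with real $V_0\in C_c^\infty$, $\eps>0$ and $\mu\ge0$. For such $V$ and $s>0$, the operator $H=-s\partial_1^2-\Delta'-V$ has an orthonormal basis of real Schwartz eigenfunctions $v_a$, with eigenvalues $\lambda_a\to\infty$. Put $p_{ab}=\langle v_a,\partial_1v_b\rangle=-p_{ba}$. From $[H,x_1]=-2s\partial_1$ we get
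\[
(\lambda_a-\lambda_b)\langle v_a,x_1v_b\rangle=-2s\,p_{ab}.
\]
In particular $p_{ab}=0$ when $\lambda_a=\lambda_b$, and we omit such pairs from sums involving $p_{ab}$. Expanding $1=-2\langle\partial_1v_a,x_1v_a\rangle$ in the eigenbasis, and pairing $(H-\lambda_a)\partial_1v_a=(\partial_1V)v_a$ with $\partial_1v_a$, we obtain
\begin{equation}\label{eq:sumrules}
\sum_b\frac{p_{ab}^2}{\lambda_b-\lambda_a}=\frac1{4s},\qquad
\sum_b(\lambda_b-\lambda_a)\,p_{ab}^2=\frac12\int\partial_1V\,\partial_1(v_a^2)\dd x .
\end{equation}

The next lemma says that one step of the lifting argument tolerates an additional potential of Hardy type at no cost.

\begin{lemma}\label{lem:step}
Let $\alpha\ge3/2$ and $c(\alpha)=\frac{(\alpha-2)_+}{3(\alpha-1)}$. Let $V$ be confining on $\R^m$, let $\xi\in C_c^\infty(\R^m)$ be real, and put $U=-\partial_1\xi-\xi^2$. Then
\[
\Tr[-\Delta-V-c(\alpha)U]_-^\alpha\le L^\cl_{\alpha,1}\int_\R\tr[-\Delta'-V(x_1,\cdot)]_-^{\alpha+\frac12}\dd x_1 .
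\]
For $m=1$ the integrand is to be read as $V_+^{\alpha+1/2}$.
\end{lemma}

\begin{proof}
For $\alpha\le2$ this is \eqref{eq:LW} with $\mathcal V=[-\Delta'-V]_-$. Let $\alpha>2$ and $c=c(\alpha)$. For $0<s\le1$ put
\[
H_s=-s\partial_1^2-\Delta'-V-scU,\qquad f(s)=\Tr[H_s]_-^\alpha,\qquad \Gamma_s=[H_s]_-^{\alpha-1}.
\]
We claim that
\begin{equation}\label{eq:claim}
\Tr(-\partial_1^2\,\Gamma_s)-\frac{f(s)}{2\alpha s}\ge c\Tr(U\Gamma_s).
\end{equation}
Use the eigenbasis of $H_s$. Write $g(\lambda)=\lambda_-^{\alpha-1}$ and $g_a=g(\lambda_a)$, and let $\bar g_{ab}$ be the mean value of $g$ between $\lambda_a$ and $\lambda_b$. Only finitely many $g_a$ are nonzero, so the sums below converge absolutely. Multiplying the first identity in \eqref{eq:sumrules} by $2(\lambda_a)_-^\alpha/\alpha$, summing over $a$ and symmetrizing, we find $f(s)/(2\alpha s)=\sum_{a,b}p_{ab}^2\,\bar g_{ab}$. Hence the left side of \eqref{eq:claim} equals
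\[
\sum_{a,b}p_{ab}^2\Big(\frac{g_a+g_b}{2}-\bar g_{ab}\Big).
\]
On the other hand, with $\xi_{ab}=\langle v_a,\xi v_b\rangle$, an integration by parts gives
\begin{align*}
\Tr(U\Gamma_s)&=\sum_ag_a\big(2\langle\xi v_a,\partial_1v_a\rangle-\|\xi v_a\|^2\big)\\
&=\sum_{a,b}\Big((g_a-g_b)\,\xi_{ab}\,p_{ba}-\frac{g_a+g_b}{2}\,\xi_{ab}^2\Big)
\le\sum_{g_a+g_b>0}p_{ab}^2\,\frac{(g_a-g_b)^2}{2(g_a+g_b)} .
\end{align*}
This is the standard comparison between classical and quantum Fisher information \cite{BC}. The claim now follows from Lemma \ref{lem:trap} below.

Since $H_s$ is affine in $s$, the function $f$ is convex, and $f'(s)=-\alpha\Tr((-\partial_1^2-cU)\Gamma_s)$ almost everywhere. By \eqref{eq:claim}, $\sqrt s\,f(s)$ is nonincreasing. (For $U=0$ this is the argument of \cite{Stubbe}.) Together with \eqref{eq:LW} and scaling, this gives
\[
f(1)\le\sqrt s\,f(s)\le L^\cl_{\alpha,1}\int_\R\tr[-\Delta'-(V+scU)(x_1,\cdot)]_-^{\alpha+\frac12}\dd x_1 .
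\]
The integrand is bounded and compactly supported, uniformly in $s$. Letting $s\to0$ completes the proof.
\end{proof}

It remains to supply the lower bound on the error of the trapezoidal rule.

\begin{lemma}\label{lem:trap}
Let $\alpha>2$, $\lambda_a<\lambda_b$ and $\lambda_a<0$. In the notation above,
\[
\frac{g_a+g_b}{2}-\bar g_{ab}\ge c(\alpha)\,\frac{(g_a-g_b)^2}{2(g_a+g_b)} .
\]
\end{lemma}

\begin{proof}
If $\lambda_b>0$, replacing it by $0$ increases $\bar g_{ab}$ and changes nothing else. So assume $\lambda_b\le0$. Put $\kappa=(g_a+g_b)/2$, $u=(g_a-g_b)/(g_a+g_b)$ and $\beta=3c(\alpha)\in(0,1)$. The right side is $\kappa\beta u^2/3$. Substitute $g(\lambda)=\kappa(1+\tau)$ with $|\tau|\le u$. Then $|\mathrm d\lambda|$ is a constant multiple of $(1+\tau)^{-\beta}\dd\tau$, and the left side equals
\[
\kappa\,\frac{\int_0^u\tau\,(w_--w_+)\dd\tau}{\int_0^u(w_-+w_+)\dd\tau},\qquad w_\pm=(1\pm\tau)^{-\beta}.
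\]
By concavity of $\tanh$ on $[0,\infty)$,
\[
\frac{w_--w_+}{w_-+w_+}=\tanh(\beta\operatorname{artanh}\tau)\ge\beta\tau .
\]
Since $w_-+w_+$ is increasing, the mean of $\tau^2$ on $[0,u]$ with this weight is at least $u^2/3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lift}]
Take real $V_0,\xi_2,\dots,\xi_d\in C_c^\infty(\R^d)$. Put $V=V_0-\eps|x|^2$, $U_j=-\partial_j\xi_j-\xi_j^2$ and $b_j=c(\frac{j+1}2)=\frac{(j-3)_+}{3(j-1)}$, and let
\[
h(x_1)=-\Delta'-\Big(V+\sum_{j=2}^db_jU_j\Big)(x_1,\cdot).
\]
For $j=2,\dots,d$ in turn, apply Lemma \ref{lem:step} in the direction $x_j$ with $\alpha=(j+1)/2$, keeping $x_1,\dots,x_{j-1}$ fixed. The $j$-th step removes $-\partial_j^2-b_jU_j$. Since $\frac2{3\pi}\prod_{j=2}^dL^\cl_{(j+1)/2,1}=L^\cl_{1,d}$, we arrive at
\[
\frac2{3\pi}\int_\R\tr h(x_1)_-^{3/2}\dd x_1\le L^\cl_{1,d}\int_{\R^d}(V_0)_+^{1+\frac d2}\dd x .
\]
Combining this with \eqref{eq:Young} and letting $\eps\to0$, we get
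\[
\frac{\pi^2}{3}\int\tr R^3+\sum_{j=2}^dT_j\ge\int\Big(V_0\rho-L^\cl_{1,d}(V_0)_+^{1+\frac d2}\Big)+\sum_{j=2}^db_j\int\big(\xi_j\partial_j\rho-\xi_j^2\rho\big).
\]
The supremum of the first integral on the right over $V_0$ is $E$. The supremum of $\int(\xi_j\partial_j\rho-\xi_j^2\rho)$ over $\xi_j$ is $F_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:remainder}]
By \eqref{eq:RS} and Proposition \ref{prop:lift},
\[
\tfrac43T_1+\sum_{j\ge2}T_j\ge E+\sum_{j\ge4}b_jF_j .
\]
Apply this to the orthonormal functions
\begin{equation}\label{eq:scale}
u_a^\sharp(x)=u_a\big(\tfrac{\sqrt3}{2}\,\sigma x_1,\ \sigma x'\big),\qquad\sigma=\theta_d^{-1/2}.
\end{equation}
This change of variables preserves volume, so $E$ is unchanged, and we obtain $T\ge\theta_dE+\sum_jb_jF_j$. Now average over the cyclic permutations of the coordinates.
\end{proof}

\section{The first direction}\label{sec:first}

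The constant $\pi^2/4$ in \eqref{eq:RS} is sharp, whereas Proposition \ref{prop:lift} calls for $\pi^2/3$. We can reach the latter at the price of the error terms
\[
I_j=\|(1-P)\partial_jP\|_{\rm HS}^2,\qquad I=\sum_{j=1}^dI_j .
\]

\begin{proposition}\label{prop:first}
For $d\ge4$ and admissible $P$,
\begin{equation}\label{eq:first}
T_1+3I_1\ge\frac{\pi^2}{3}\int_\R\tr R^3\dd x_1 .
\end{equation}
Consequently,
\begin{equation}\label{eq:key}
T+\frac3d\,I\ge E+c_dF .
\end{equation}
\end{proposition}

\begin{proof}
Inequality \eqref{eq:key} follows from \eqref{eq:first} and Proposition \ref{prop:lift} by averaging over cyclic permutations. To prove \eqref{eq:first}, we work over the real numbers, write $t=x_1$ and denote $\partial_t$ by a prime. Inner products and norms of operators are Hilbert--Schmidt.

Fix $0<\delta<1/2$ and define $W(t):L^2(\R^{d-1})\to\R^N$ by
\[
(W(t)\phi)_a=\sqrt{1-2\delta}\,\langle u_a(t,\cdot),\phi\rangle .
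\]
Put $Q=WW^*$ and $S=W^*W=(1-2\delta)R$. As in \cite{RS}, we consider the cumulative mass matrix
\[
A(t)=\delta+\int_{-\infty}^tQ(y)\dd y ,
\]
which satisfies $\delta\le A\le1-\delta$ by orthonormality. Our auxiliary function is
\[
\ell(s)=\log\frac{1-s}{s}=\mathrm{p.v.}\int_\Sigma\frac{\mathrm dz}{s-z},\qquad 0<s<1,\quad\Sigma=\R\setminus[0,1],
\]
with the principal value taken at infinity. Define
\[
Y=\ell(A)WS,\qquad B=W^*\ell(A)W,\qquad M(z)=W^*(A-z)^{-1}W .
\]
Since $\ell(A)'=-\int_\Sigma(A-z)^{-1}Q(A-z)^{-1}\dd z$ and $Q'=W'W^*+WW'^*$, we have
\begin{equation}\label{eq:flux}
\big(\tr\ell(A)Q^2\big)'=2\langle W',Y+WB\rangle-\int_\Sigma\tr\big(M(z)^2S\big)\dd z .
\end{equation}

We begin with the last term. Let $k(z)=\log(1-1/z)$. From $\tr\big((M-kS)S(M-kS)\big)\ge0$ we get
\[
\tr(M^2S)\ge2k\tr(MS^2)-k^2\tr S^3 .
\]
Integrating this with the help of Lemma \ref{lem:int} below, we find
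\begin{equation}\label{eq:cubic}
\int_\Sigma\tr(M^2S)\dd z\ge\tr\big(W^*(\ell(A)^2+\pi^2)WS^2\big)-\frac{2\pi^2}{3}\tr S^3=\|Y\|^2+\frac{\pi^2}{3}\tr S^3 .
\end{equation}

For the first term, fix $t$ and let $\Pi$ be the orthogonal projection, in the space of Hilbert--Schmidt operators, onto the closure of $\{WX:X=X^*\text{ bounded}\}$. For symmetric $X$,
\[
\langle Y-WB,WX\rangle=\tr\big((SB-BS)X\big)=0 ,
\]
so $\Pi Y=WB$. Writing $Y+WB=(Y-WB)+2WB$, we conclude that
\begin{align}
2\langle W',Y+WB\rangle&\le\|(1-\Pi)W'\|^2+\|Y-WB\|^2+4\|\Pi W'\|^2+\|WB\|^2\notag\\
&=\|W'\|^2+3\|\Pi W'\|^2+\|Y\|^2 .\label{eq:cross}
\end{align}
The decomposition $\partial_1u_a=P\partial_1u_a+(1-P)\partial_1u_a$ gives $W'=CW+W_\perp$, where $C$ is an antisymmetric $N\times N$ matrix and $\int\|W_\perp\|^2\dd t=(1-2\delta)I_1$. Since $W^*CW$ is antisymmetric, $\Pi(CW)=0$. Hence $\|\Pi W'\|\le\|W_\perp\|$.

The left side of \eqref{eq:flux} integrates to zero over $\R$. Thus \eqref{eq:cubic} and \eqref{eq:cross} yield
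\[
(1-2\delta)(T_1+3I_1)\ge(1-2\delta)^3\,\frac{\pi^2}{3}\int_\R\tr R^3\dd t ,
\]
and we let $\delta\to0$.
\end{proof}

The two integrals used in \eqref{eq:cubic} are the following.

\begin{lemma}\label{lem:int}
For $0<s<1$,
\[
2\int_\Sigma\frac{k(z)}{s-z}\dd z=\ell(s)^2+\pi^2,\qquad\int_\Sigma k(z)^2\dd z=\frac{2\pi^2}{3}.
\]
\end{lemma}

\begin{proof}
Substitute $z=(1-e^y)^{-1}$ with $y\in\R\setminus\{0\}$, so that $k(z)=y$. The second integral becomes $\int_\R y^2e^y(e^y-1)^{-2}\dd y=2\pi^2/3$. With $\ell=\ell(s)$, the first one becomes
\[
\int_\R y\Big(\frac1{e^y-1}+\frac1{e^{y-\ell}+1}\Big)\dd y .
\]
Split the bracket into the three functions
\[
\frac1{e^y-1}+\1(y<0),\qquad\frac1{e^{y-\ell}+1}-\1(y<\ell),\qquad\1(y<\ell)-\1(y<0).
\]
They contribute $\pi^2/3$, $\pi^2/6$ and $\ell^2/2$, respectively.
\end{proof}

\section{Minimizing states}\label{sec:min}

In general $I$ cannot be controlled by $F$. It can be, however, for a state which solves a self-consistent equation, and for a lower bound it is enough to consider such states. Self-consistent optimizers for Lieb--Thirring inequalities were studied by Frank, Gontier and Lewin \cite{FGL}. We use a confined problem, for which existence is elementary.

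\begin{proposition}\label{prop:bounded}
Let $d\ge4$, and let $0\le\gamma\le1$ satisfy $\Tr(-\Delta+|x|^2)\gamma<\infty$ and $\rho\le\rho_0$ for some constant $\rho_0$. Then
\[
T\ge E-\eps_d\,K^\cl_d\,\rho_0^{2/d}\Tr\gamma,\qquad\text{where}\quad\eps_d=\frac{9(d+2)}{4c_d\,d^3}.
\]
\end{proposition}

\begin{proof}
Let $\Phi_0(r)=K^\cl_dr^{1+2/d}$. Choose $\Phi$ with $\Phi(0)=\Phi'(0)=0$, $\Phi''\in C_c^\infty(0,\rho_0)$ and $0\le\Phi''\le\Phi_0''$. Then $\Phi\le\Phi_0$, the function $\Phi'$ is bounded, and
\[
r\,\Phi''(r)\le\Lambda:=\frac{2(d+2)}{d^2}K^\cl_d\rho_0^{2/d}.
\]
For $\eps>0$ put
\[
\mu=\frac{9\Lambda}{8c_d\,d}+\frac32\sqrt\eps,\qquad H_0=-\Delta+\eps|x|^2+\mu,\qquad J(\gamma)=\Tr(H_0\gamma)-\int\Phi(\rho_\gamma)\dd x .
\]
We will show that $J(\gamma)\ge0$ for all $0\le\gamma\le1$. The proposition follows by letting $\eps\to0$ and $\Phi\uparrow\Phi_0$ on $[0,\rho_0]$.

\emph{Step 1: there is a self-consistent minimizer.} We have
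\[
J(\gamma)\ge\tfrac12\Tr(H_0\gamma)-\Tr\big[\tfrac12H_0-\|\Phi'\|_\infty\big]_- .
\]
Since $H_0$ has compact resolvent, a minimizing sequence has a subsequence which converges in trace norm. As $\Phi$ is Lipschitz, the limit $\gamma_*$ is a minimizer. Let $\rho_*$ be its density, and put
\[
V_0=\Phi'(\rho_*),\qquad H=H_0-V_0,\qquad P=\1(H<0).
\]
The projection $P$ has finite rank. By convexity of $\Phi$,
\[
J(P)\le\Tr(HP)+\int\big(V_0\rho_*-\Phi(\rho_*)\big)\le\Tr(H\gamma_*)+\int\big(V_0\rho_*-\Phi(\rho_*)\big)=J(\gamma_*).
\]
So $P$ is a minimizer as well, and equality holds throughout. This forces $\Phi$ to be affine between $\rho_*(x)$ and $\rho_P(x)$ for almost every $x$, whence $V_0=\Phi'(\rho_P)$. By elliptic regularity and bootstrapping, the eigenfunctions of $H$ are smooth and tend to zero at infinity. Since $\Phi'$ vanishes near $0$, it follows that $V_0\in C_c^\infty$. Therefore $V=V_0-\eps|x|^2-\mu$ is confining and $P$ is admissible.

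\emph{Step 2: the bound on $I$.} In the rest of the proof $\rho$, $T$, $E$, $F$ and $I$ refer to $P$, and $N=\Tr P$. Sum the identities \eqref{eq:sumrules}, with $s=1$, over all $a$ with $\lambda_a<0$ and over the $d$ coordinate directions. The terms with $\lambda_b<0$ cancel by antisymmetry. With $w_{ab}=|\langle v_a,\nabla v_b\rangle|^2$, and all sums taken over $\lambda_a<0\le\lambda_b$, we obtain
\[
\sum\frac{w_{ab}}{\lambda_b-\lambda_a}=\frac{dN}{4},\qquad
\sum(\lambda_b-\lambda_a)w_{ab}=\frac12\int\Phi''(\rho)|\nabla\rho|^2+\eps dN\le2\Lambda F+\eps dN .
\]
Since $I=\sum w_{ab}$, the Cauchy--Schwarz inequality gives $I^2\le\frac{dN}{4}(2\Lambda F+\eps dN)$. Hence
\[
\frac3d\,I\le\sqrt{\frac{9\Lambda NF}{2d}}+\frac32\sqrt\eps\,N\le c_dF+\mu N .
\]
Inserting this into \eqref{eq:key}, we find $J(P)\ge T+\mu N-E\ge0$.
\end{proof}

\section{Localization in the density}\label{sec:loc}

We now cut a general state into pieces on which $\rho^{2/d}$ varies by at most a factor $e$. Cutting along the level sets of $\rho$ is the method of \cite{SS}. Here the pieces are so wide that the localization error is $O(F/d)$, and Theorem \ref{thm:remainder} takes care of $F$.

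\begin{proof}[Proof of \eqref{eq:main}]
For $d\le90$ we have $1+14/d>2/\sqrt3$, so \eqref{eq:record} applies. Let $d\ge91$. Since $\sum_{j=3}^{90}j^{-1}\le\log(181/5)$,
\[
c_d\ge c_{91}\ge\frac{88-2\log(181/5)}{273}>0.296 .
\]
Let $P$ be admissible. We claim that
\begin{equation}\label{eq:kd}
T\ge\big(1-25.1\,d^{-2}\big)E .
\end{equation}
We may assume that $T\le E$. Then Theorem \ref{thm:remainder} gives
\begin{equation}\label{eq:Fsmall}
F\le\frac{1-\theta_d}{c_d}\,E\le\frac{\log(4/3)}{c_d\,d}\,E\le\frac Ed .
\end{equation}

Let $\eta$ be the continuous function which vanishes outside $[-d/2,0]$, equals $1$ on $[-d/2+3,-3]$, and is affine on the two remaining intervals. With $n=\int\eta^2=d/2-4$, we have
\begin{equation}\label{eq:eta}
\int\eta'^2=\frac23,\qquad\int\eta^{2+\frac4d}\ge n-\frac8{3d},\qquad\int\eta(s)^2e^{-2s/d}\dd s\le(e-1)\,n .
\end{equation}
To see the last bound, symmetrize the exponential about $s=-d/4$. The result increases with $|s+d/4|$ while $\eta^2$ decreases. So Chebyshev's integral inequality applies, and the mean of $e^{-2s/d}$ over $[-d/2,0]$ is $e-1$.

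For $t\in\R$ put $\chi_t=\eta(\log\rho-t)$, with $\chi_t=0$ where $\rho=0$. This function is Lipschitz and compactly supported. The operator $\gamma_t=\chi_tP\chi_t$ satisfies $0\le\gamma_t\le1$, and its density is $\chi_t^2\rho\le e^t$. Since $\int\eta\eta'=0$,
\[
\int_\R\Tr(-\Delta\gamma_t)\dd t=nT+4F\int\eta'^2 .
\]
Apply Proposition \ref{prop:bounded} to $\gamma_t$ with $\rho_0=e^t$, and integrate over $t$. This gives
\[
nT+4F\int\eta'^2\ge\Big(\int\eta^{2+\frac4d}-\eps_d\int\eta(s)^2e^{-2s/d}\dd s\Big)E .
\]
By \eqref{eq:Fsmall} and \eqref{eq:eta},
\[
\frac TE\ge1-\frac{32}{3d(d-8)}-(e-1)\eps_d\ge1-\frac{11.7+13.4}{d^2},
\]
where we used $d\ge91$ and $c_d\ge0.296$. This is \eqref{eq:kd}. Finally, by \eqref{eq:dual},
\[
L_{1,d}/L^\cl_{1,d}\le\big(1-25.1\,d^{-2}\big)^{-d/2}\le e^{12.6/d}\le1+\frac{14}d\qquad\text{for } d\ge91.\qedhere
\]
\end{proof}

\section{Low dimensions}\label{sec:low}

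In view of \eqref{eq:dual}, inequality \eqref{eq:strict} is equivalent to $k_d>\theta_d$. For $d\ge4$, choose $\eps<1-\theta_d$ in \eqref{eq:Nam} and eliminate $F$ by means of Theorem \ref{thm:remainder}. This gives
\[
k_d\ge\frac{c_d(1-\eps)+C_{d,\eps}\,\theta_d}{c_d+C_{d,\eps}}>\theta_d .
\]

For $d=3$ the remainder of Section \ref{sec:lift} vanishes, and we replace $F$ by a quantity which measures how much the level sets of $\rho$ move under translations. For admissible $P$ on $\R^3$ put
\[
V=(6\pi^2\rho)^{2/3},\qquad\Omega_t=\{V>t\},\qquad
\omega(y)=\int_0^\infty t^{3/2}\,\big|\Omega_t\,\triangle\,(\Omega_t+t^{-1/2}y)\big|\dd t .
\]
Then
\[
E=\int\Big(V\rho-\frac{V^{5/2}}{15\pi^2}\Big)=\frac1{10\pi^2}\int V^{5/2},\qquad
\omega\le8\pi^2E,\qquad\omega(y+y')\le\omega(y)+\omega(y').
\]
Below, $C$ denotes absolute constants, and $e_1,e_2,e_3$ is the standard basis.

\begin{proposition}\label{prop:rigid}
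Let $d=3$ and $0<\eps\le1$. If $P$ is admissible and $\frac43T_1+T_2+T_3\le(1+\eps)E$, then
\[
\omega(re_3)\le C\big(r^2+\eps^{1/4}\big)E\qquad\text{for all } r\in\R .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: lifting with an explicit deficit.} Consider the operators
\[
G(x_1,x_2)=4\pi\sum_a|u_a(x_1,x_2,\cdot)\rangle\langle u_a(x_1,x_2,\cdot)|\qquad\text{on } L^2(\R).
\]
Apply \eqref{eq:Young} with $h=-\partial_2^2-G(x_1,\cdot)$, and then \eqref{eq:LW} with $L^\cl_{3/2,1}=3/16$. This gives $T_2+\frac{\pi^2}3\int\tr R^3\ge\frac1{8\pi}\iint\tr G^2$. Together with \eqref{eq:RS}, we have
\begin{equation}\label{eq:two}
\tfrac43T_1+T_2+T_3\ge\frac1{4\pi}\iint\Big(\tr(-\partial_3^2G)+\frac12\tr G^2\Big)\dd x_1\dd x_2 .
\end{equation}
For $t>0$ let $S_t=(G-t)_+^{1/2}$, and let $\rho_t(x)$ be its density. Applying \eqref{eq:Young} to $S_t/\pi$ and $h=-\partial_3^2-4\rho_t$, and using \eqref{eq:LW} again, we get
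\[
\tr(-\partial_3^2S_t)+\frac13\tr S_t^3\ge2\int\rho_t^2\dd x_3 .
\]
We integrate this against $t^{-1/2}\dd t$, using the identities
\[
\int_0^\infty S_t\frac{\mathrm dt}{\sqrt t}=\frac\pi2G,\qquad
\frac13\int_0^\infty S_t^3\frac{\mathrm dt}{\sqrt t}=\int_0^\infty tS_t\frac{\mathrm dt}{\sqrt t}=\frac\pi8G^2 .
\]
It follows that $\rho=\frac1{2\pi^2}\int_0^\infty\rho_t\,t^{-1/2}\dd t$, and that the right side of \eqref{eq:two} is at least
\[
\frac1{2\pi^2}\int_{\R^3}\int_0^\infty(2\rho_t^2+t\rho_t)\frac{\mathrm dt}{\sqrt t}\dd x .
\]
With $\rho_t^\cl=\frac14(V-t)_+$ we can write
\[
2\rho_t^2+t\rho_t=\big[V\rho_t-2(\rho_t^\cl)^2\big]+2(\rho_t-\rho_t^\cl)^2+(t-V)_+\rho_t .
\]
The term in square brackets contributes exactly $E$. So our assumption implies
\[
\int_{\R^3}\int_0^\infty\Big(2(\rho_t-\rho_t^\cl)^2+(t-V)_+\rho_t\Big)\frac{\mathrm dt}{\sqrt t}\dd x\le2\pi^2\eps E .
\]
Using the Cauchy--Schwarz inequality where $t\le2V$, and $t\le2(t-V)$ elsewhere, we deduce that
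\begin{equation}\label{eq:close}
\int_0^\infty t^{1/2}\,\|\rho_t-\rho_t^\cl\|_{L^1}\dd t\le C\sqrt\eps\,E .
\end{equation}

\emph{Step 2: regularity of the level sets.} Let $\delta=\eps^{1/4}$. The operators
\[
D_t=\frac{4}{\delta t}\big(S_t-S_{(1+\delta)t}\big)
\]
are nonnegative. Let $n_t(x)$ denote their densities. The function $4(\rho_t^\cl-\rho^\cl_{(1+\delta)t})/(\delta t)$ takes values in $[0,1]$ and equals $\1_{\Omega_t}$ outside the set $\{t<V\le(1+\delta)t\}$. Since $(\sqrt{n_t}-\1_{\Omega_t})^2\le|n_t-\1_{\Omega_t}|$, the bound \eqref{eq:close} gives
\begin{equation}\label{eq:close2}
\int_0^\infty t^{3/2}\,\|\sqrt{n_t}-\1_{\Omega_t}\|_{L^2}^2\dd t\le C\Big(\frac{\sqrt\eps}{\delta}+\delta\Big)E=2C\eps^{1/4}E .
\end{equation}
On the other hand, the Hoffmann-Ostenhof inequality \cite{HO} states that $\int|\partial_3\sqrt{n_t}|^2\dd x_3\le\tr(-\partial_3^2D_t)$. Therefore
\begin{align*}
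\int_0^\infty t^{3/2}\big\|\sqrt{n_t}-\sqrt{n_t}(\cdot-t^{-1/2}re_3)\big\|_{L^2}^2\dd t
&\le r^2\int_0^\infty t^{1/2}\iint\tr(-\partial_3^2D_t)\dd x_1\dd x_2\dd t\\
&=8\pi^2\,\frac{1-(1+\delta)^{-1/2}}{\delta}\,r^2T_3\le8\pi^2r^2E ,
\end{align*}
because $T_3\le2E$. The proposition follows from this, \eqref{eq:close2} and the triangle inequality.
\end{proof}

Conversely, if $\omega$ is small, then the kinetic energy is almost semiclassical. We show this with a momentum decomposition in the spirit of Rumin \cite{Rumin}.

\begin{lemma}\label{lem:rumin}
Let $d=3$, and let $\varphi(x-y)$ be the kernel of $\1(-\Delta<1)$. For admissible $P$ and $\delta>0$,
\[
(1+\delta)\,T\ge E-\frac1{2\delta}\int_{\R^3}|\varphi(y)|^2\,\omega(y)\dd y .
\]
\end{lemma}

\begin{proof}
Fix $t>0$, and put $\Pi=\1(-\Delta<t)$, $\chi=\1_{\Omega_t}$ and $X=(1-\Pi)\chi\Pi$. Then
\[
\chi\le\Pi\chi\Pi+(1-\Pi)+X+X^*\le\Pi\chi\Pi+(1+\delta)(1-\Pi)+\delta^{-1}X^*X .
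\]
Take the expectation in $P$. Using $P\le1$ and $2\|X\|_{\rm HS}^2=\|[\chi,\Pi]\|_{\rm HS}^2$, we get
\[
\int_{\Omega_t}\rho\le\frac{t^{3/2}}{6\pi^2}|\Omega_t|+(1+\delta)\Tr(1-\Pi)P+\frac{t^{3/2}}{2\delta}\int|\varphi(y)|^2\,\big|\Omega_t\triangle(\Omega_t+t^{-1/2}y)\big|\dd y .
\]
Integration over $t$ gives the result.
\end{proof}

\begin{proof}[Proof of \eqref{eq:strict} for $d=3$]
Suppose that there is a sequence of admissible projections along which $T/E\to\theta_3$. The rescaled states \eqref{eq:scale} satisfy
\[
\tfrac43T_1^\sharp+T_2^\sharp+T_3^\sharp=\theta_3^{-1}T,\qquad E^\sharp=E,\qquad\omega^\sharp(re_3)=\omega(\sigma re_3).
\]
Proposition \ref{prop:rigid} thus gives $\limsup\omega(re_3)/E\le Cr^2$ for every $r$. By permuting the coordinates, the same holds for $e_1$ and $e_2$. Subadditivity now implies, for every $y\in\R^3$ and every integer $m\ge1$,
\[
\limsup\frac{\omega(y)}{E}\le\sum_{j=1}^3m\,\limsup\frac{\omega(y_je_j/m)}{E}\le\frac{C|y|^2}{m}.
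\]
Hence $\omega(y)/E\to0$ for every $y$. Since $\omega/E$ is uniformly bounded and $\varphi\in L^2$, Lemma \ref{lem:rumin} and dominated convergence yield $(1+\delta)\theta_3\ge1$ for every $\delta>0$. This contradicts $\theta_3<1$. As $k_3\ge\theta_3$ by \eqref{eq:record}, we conclude that $k_3>\theta_3$. The proof of Theorem \ref{thm:main} is complete.
\end{proof}

\end{document}
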